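\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\GL}{{\sf GL}}
\newcommand{\SL}{{\sf SL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ep}{\varepsilon}
\newcommand{\eu}{\mathbf{e}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\PP}{\mathrm{PP}}
\newcommand{\GapP}{\mathrm{GapP}}
\newcommand{\PSPACE}{\mathrm{PSPACE}}

\begin{document}
\title{Computing with Schur algebras}
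\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every odd prime $p$, the decomposition numbers of
Schur algebras in characteristic $p$ are $\PSPACE$-complete under
counting reductions. The same is true of the weight multiplicities of
simple modules, the characters of tilting modules, and the
decomposition numbers of symmetric groups. As a result, none of these
numbers is given by a counting formula, even one with signs, unless
$\PP=\PSPACE$. The proof builds an arbitrary space-bounded computation
into the contravariant form on a Weyl module.
\end{abstract}

\maketitle
\parskip=2pt

\section*{Introduction}

Let $p$ be a prime and let $V$ be an $n$-dimensional vector space over
$\F=\F_p$. The modules for the Schur algebra
$S(n,r)=\End_{\Sigma_r}(V^{\otimes r})$ are the polynomial
representations of $\GL_n$ of degree $r$ (see \cite{Gr}). For each
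partition $\lambda$ of $r$ with at most $n$ parts there is a Weyl
module $\Delta(\lambda)$, with simple quotient $L(\lambda)$.

Doty and Giaquinto \cite{DG} presented the rational Schur algebra by
Chevalley generators and weight idempotents $1_\mu$, and found simple
bases for its integral form. So the algebra is completely explicit,
and so are its Weyl modules. The central problem of the subject is to
do as well for the simple modules: to find the rank of $1_\mu$ on
$L(\lambda)$, or equivalently the decomposition numbers
$[\Delta(\lambda):L(\mu)]$.

In characteristic zero this rank counts tableaux. For the $q$-Schur
algebra at a complex root of unity the answer is given by
Kazhdan--Lusztig polynomials \cite{VV}, which are signed counts of
paths \cite{Br}. In characteristic $p$, Williamson \cite{Wi} showed
that these polynomials do not suffice in the range predicted by
Lusztig and by James. Riche and Williamson \cite{RW} gave an answer
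for all $p$ in terms of $p$-Kazhdan--Lusztig polynomials. Those,
however, are computed from ranks modulo $p$ of matrices of exponential
size. One would like to replace the ranks by a count of combinatorial
objects, with signs if necessary.

In this paper we show that this is impossible for every odd $p$,
unless two complexity classes which are believed to differ coincide
(Corollary \ref{cor:noformula}). In fact we determine the complexity
of the problem. Decomposition numbers can be computed in polynomial
space, and every problem solvable in polynomial space reduces to a
signed sum of products of them (Theorem \ref{thm:main}). Behind this
lies an algebraic statement: up to a known factor, the total rank of
the flattenings of any tensor in $(\F^2)^{\otimes\ell}$ is the
dimension of a piece of a simple module (Theorem \ref{thm:tensor}).

Our approach has three steps. First we cut out a piece of a Weyl
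module on which the contravariant form is multiplication by an Euler
class in the cohomology of a product of flag varieties. Then we show
that Schubert calculus on Grassmannians of $2$-planes can perform any
linear map over $\F$. Finally, we use the identity
$\frac{d}{dt}(x+t)^p=0$ to make the form degenerate at many places at
once. Its first nonvanishing term is a matrix of exponential size
which we can prescribe.

The idea of computing matrix products by Schubert calculus inside an
intersection form is due to Williamson \cite{Wi}, who used it to
produce $1\times1$ forms divisible by large primes. Euler classes
appear as intersection forms in \cite{JMW}. Our first step uses the
translation functors of \cite{BK,CR}, and is modelled on the relations
in Webster's tensor product algebras \cite{We}. The use of complexity
theory to rule out combinatorial formulas is surveyed in \cite{Pa}.
For ordinary characters of symmetric groups it was carried out in
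\cite{IPP}; there a formula with signs exists, and it is a positive
formula that is excluded. We know of no earlier result excluding
formulas with signs for modular characters.

The prime $2$ is not covered by our argument; see Remark
\ref{rem:scope}.

\section{Main results}\label{sec:main}

From now on $p$ is a fixed odd prime. We consider the following four
functions of a pair of partitions $\lambda,\mu$ of the same integer
$r$:
\begin{gather}
[\Delta(\lambda):L(\mu)], \tag{a}\\
\dim 1_\mu L(\lambda), \tag{b}\\
(T(\lambda):\Delta(\mu)), \tag{c}\\
[S^\lambda:D^\mu]. \tag{d}
\end{gather}
Here $T(\lambda)$ is the indecomposable tilting module. In (d),
$S^\lambda$ is a Specht module, $\mu$ is $p$-regular, and $D^\mu$ is a
simple $\F\Sigma_r$-module. The first three functions do not depend on
$n$, provided the partitions have at most $n$ parts. Partitions are
given as Young diagrams, that is, in unary, and values are written in
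binary.

A function is in $\#\mathrm{P}$ if it counts objects of polynomial
size having a property that can be checked in polynomial time. It is
in $\GapP$ if it is a difference of two such functions. The class
$\GapP$ is closed under sums over objects of polynomial size and under
products of polynomially many factors \cite{FFK}. Thus it contains the
usual formulas of algebraic combinatorics, alternating or not. The
class $\PP$ consists of the languages $\{x \mid g(x)>0\}$ with
$g\in\GapP$. A superscript $\phi$ means that the checking procedure
may ask for values of $\phi$. The counting hierarchy
$\PP\subseteq\PP^{\PP}\subseteq\cdots$ lies within $\PSPACE$, the
class of languages decidable in polynomial space.

\begin{thm}\label{thm:main}
Let $\phi$ be any of the functions {\rm(a)--(d)}. Then $\phi$ is
computable in polynomial space, and $\PP^{\phi}=\PSPACE$.
\end{thm}

\begin{cor}\label{cor:noformula}
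If one of the functions {\rm(a)--(d)} lies in $\GapP$, then
$\PP=\PSPACE$. If one of them can be computed in polynomial time with
an oracle from the counting hierarchy, then that hierarchy collapses
and equals $\PSPACE$.
\end{cor}

For a refinement of (b) we can use ordinary reductions. Let $V_t^*$ be
the dual of the natural $\GL_t$-module, with basis $x_1,\dots,x_t$, so
that $e_{ab}x_s=-\delta_{as}x_b$. For a $\GL_t$-module $M$, consider
the endomorphism
$$
X=-t-\sum_{a,b}e_{ab}\otimes e_{ba}
$$
of $M\otimes V_t^*$. For $i\in\F$ let $E_iM$ be its generalized
$i$-eigenspace. For $m\in\Z$ let $R_mM$ be the sum of the weight
spaces of $M$ whose weights have last coordinate $m$; this is a
$\GL_{t-1}$-module. A {\em word} is a composite $\FF$ of these exact
functors which takes $\GL_n$-modules to vector spaces. The indices $m$
are written in unary.

\begin{thm}\label{thm:word}
The function $(\FF,\lambda)\mapsto\dim\FF L(\lambda)$ is computable in
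polynomial space, and is $\PSPACE$-hard under polynomial-time Turing
reductions.
\end{thm}

Finally we state the algebraic result on which the others rest. Let
$\Sigma$ be a finite set. We say that $f:\Sigma^\ell\to\F$ has
{\em width} at most $d$ if there are $d\times d$ matrices $M_{j,a}$
over $\F$ with
$$
f(a_1,\dots,a_\ell)=(M_{\ell,a_\ell}\cdots M_{1,a_1})_{11}.
$$
Such a function is always specified by its matrices. For
$S\subseteq\{1,\dots,\ell\}$, let $f_S$ be $f$ regarded as a matrix,
with rows indexed by $\Sigma^S$ and columns by the remaining
coordinates. Set
$$
\rho(f)=\sum_S\rank f_S .
$$

\begin{thm}\label{thm:tensor}
For each $d$ there is a polynomial-time algorithm which, given a
function $f:\{0,1\}^\ell\to\F$ of width at most $d$, produces a
partition $\lambda$, a word $\FF$, and a positive integer $C$ such
that
$$
\dim\FF L(\lambda)=C\,\rho(f).
$$
\end{thm}

Theorem \ref{thm:tensor} is proved in sections
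\ref{sec:chains}--\ref{sec:pf:tensor}, and the other two theorems in
section \ref{sec:pf:main}.

\section{Chains}\label{sec:chains}

A {\em chain} is a sequence of {\em layers} $c=1,\dots,h$. The layer
$c$ is a pair $(k_c,q_c)$ of nonnegative integers with
$N_c=k_c+q_c>0$. Some of the layers with $q_c>0$ are declared to be
{\em marked}.

To the layer $c$ we attach an ordered list of $N_c$ variables. Let
$U_c$ consist of the first $k_c$ of them and $Q_c$ of the others, and
let $z_c$ be the last variable of $Q_c$. Let $H_c$ be the quotient of
the polynomial ring over $\F$ in these $N_c$ variables by the ideal
generated by the symmetric polynomials without constant term. This is
the cohomology ring of a flag variety. In
$H=H_1\otimes\cdots\otimes H_h$ we set
\begin{equation}\label{euler}
\eu=\prod_{c<h}\ \prod_{y\in Q_c,\ x\in U_{c+1}}(x-y)\ \cdot
\prod_{c\text{ marked}}z_c^{q_c}.
\end{equation}

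\begin{prop}\label{prop:euler}
From a chain one can compute, in time polynomial in $\sum N_c$, a
partition $\lambda$ and a word $\FF$ such that
$\dim\FF L(\lambda)=\dim\eu H$.
\end{prop}

In this section we construct $\lambda$ and $\FF$. The proof is
completed in the next.

Give the layer $c$ the {\em colour} $i_c\in\{0,1\}$ with
$i_c\equiv c-1 \pmod 2$. We call its variables {\em letters}. We also
give it a list $B_c$ of $N_c$ new symbols, called {\em blocks}, and a
list $D_c$ of further blocks. The list $D_c$ has $q_c$ members if the
layer is marked, and is empty otherwise. All these letters and blocks
have colour $i_c$. Let $\tilde Q_c$ be obtained from $Q_c$ by
inserting $D_c$ just before $z_c$. We arrange all letters and blocks
in two orders:
\begin{align*}
\sigma^0&=(B_1U_1Q_1)(B_2U_2Q_2D_1)\cdots(B_hU_hQ_hD_{h-1})\,D_h,\\
\sigma^1&=(B_1U_1)(B_2U_2\tilde Q_1)\cdots
(B_hU_h\tilde Q_{h-1})\,\tilde Q_h.
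\end{align*}
The pairs whose order differs in $\sigma^0$ and $\sigma^1$ are
\begin{equation}\label{inversions}
\begin{aligned}
&(y,b)&&\text{for $y\in Q_c$ and $b\in D_{c-1}\cup B_{c+1}$},\\
&(z_c,b)&&\text{for $b\in D_c$},\\
&(y,x)&&\text{for $y\in Q_c$ and $x\in U_{c+1}$}.
\end{aligned}
\end{equation}
In each case the first member comes first in $\sigma^0$. Fix a
shortest sequence of adjacent transpositions leading from $\sigma^0$
to $\sigma^1$. It exchanges each pair in \eqref{inversions} once. We
call the orders met on the way {\em schedules}. The blocks occur in
the same order in all schedules, and the letters of layer $c$ always
lie after $B_c$ and before $B_{c+2}$.

Now we stack rectangles from top to bottom, one for each block, in
this common order. A block $b$ of colour $i_b$ has $1+i_b$ rows, of
length $m_b>0$. Let $a_b$ be the index of its first row. Working from
the bottom upward, choose the lengths as small as possible so that
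consecutive lengths differ by at least $2$ and
$$
\theta_b:=m_b+1-a_b\equiv i_b\pmod p .
$$
Recall that the content of the box in row $a$ and column $j$ is $j-a$.
Thus $\theta_b$ is the content of the box which can be added to the
first row of $b$. We call the block {\em full} if this box has been
added, and {\em empty} otherwise. The lower right corner of every
rectangle has content congruent to $-1$. Since $p$ is odd, this
residue is neither $0$ nor $1$.

A {\em state} is a partition consisting of an initial segment of the
blocks, each either full or empty. We regard it as a weight of
$\GL_t$, where $t$ is its number of rows. Let $\lambda$ be the state
containing all blocks, in which the blocks of the lists $B_c$ are full
and those of the lists $D_c$ are empty.

A schedule $\sigma$ defines a word $\FF_\sigma$. Replace each letter
of colour $i$ by $E_i$, and each block $b$ by $1+i_b$ factors
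$R_{m_b}$. As usual, the factors are applied from right to left. The
word in Proposition \ref{prop:euler} is $\FF=\FF_{\sigma^1}$.

A {\em history} for $\sigma$ is a sequence of states, starting at
$\lambda$, obtained by reading $\sigma$ from right to left. At a
letter we empty a full block of the same colour. At a block we delete
that block, which is required to be empty.

\begin{lem}\label{lem:histories}
For every schedule, the histories correspond to the families $T$ of
bijections from the letters of layer $c$ to $B_c$ $(1\le c\le h)$,
where the letter $y$ empties the block $T(y)$.
\end{lem}

\begin{proof}
Every such family defines a history. Conversely, a block of $B_c$ must
be emptied by a letter of its colour standing to its right. Such a
letter belongs to one of the layers $c,c+2,\dots$. By descending
induction on $c$, the letters of layer $c$ empty exactly the blocks of
$B_c$.
\end{proof}

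\section{The lattice $M_\sigma$}\label{sec:lattice}

Let $\OO=\Z_{(p)}$. In this section $\Delta(\kappa)$ denotes the Weyl
module over $\OO$. It carries the contravariant form, normalized so
that its highest weight generator has norm $1$. We give $V_t^*$ the
contravariant form for which the $x_a$ are orthonormal. The operator
$X$ is self-adjoint.

Let $f$ be the generator of $\Delta(\kappa)$, and write
$d_a=\kappa_a-a$. By the tensor identity and Kempf's vanishing theorem
\cite{Ja}, the submodules generated by
$f\otimes x_t,\dots,f\otimes x_a$ filter $\Delta(\kappa)\otimes V_t^*$.
The section generated by $f\otimes x_a$ is $\Delta(\kappa-\ep_a)$ if
$\kappa-\ep_a$ is dominant, and is zero otherwise. A direct
calculation gives
\begin{equation}\label{Xaction}
\begin{gathered}
(X-d_a)(f\otimes x_a)=\sum_{s>a}e_{sa}(f\otimes x_s),\\
e_{as}(f\otimes x_a)=-f\otimes x_s\quad(s>a).
\end{gathered}
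\end{equation}
So $X$ acts on that section by $d_a$, the content of the box removed.
It follows that $E_i$ is defined over $\OO$ on modules with a Weyl
filtration, as an orthogonal direct summand, and commutes with
reduction modulo $p$. The same is true of $R_m$. We set
$$
M_\sigma=\FF_\sigma\Delta(\lambda).
$$
The functors are exact and commute with contravariant duality. Hence
$\dim\FF_\sigma L(\lambda)$ is the rank modulo $p$ of the form on
$M_\sigma$.

If $\kappa-\ep_a$ is dominant, let $f^a$ be the component of
$f\otimes x_a$ in the $d_a$-eigenspace of $X$ over $\Q$. It is a
highest weight vector of weight $\kappa-\ep_a$. Its norm is given by
the following classical formula.

\begin{lem}\label{lem:norm}
$\displaystyle\langle f^a,f^a\rangle=\langle f,f\rangle
\prod_{s>a}\frac{d_a-d_s-1}{d_a-d_s}$.
\end{lem}

\begin{proof}
Put $\phi_a=\langle(\zeta-X)^{-1}(f\otimes x_a),f\otimes x_a\rangle
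/\langle f,f\rangle$, a rational function of $\zeta$. By
\eqref{Xaction} and contravariance,
$(\zeta-d_a)\phi_a=1-\sum_{s>a}\phi_s$. Descending induction gives
$$
\phi_a=\frac1{\zeta-d_a}\prod_{s>a}\frac{\zeta-d_s-1}{\zeta-d_s}.
$$
Now take the residue at $\zeta=d_a$.
\end{proof}

To a history $T$ we attach a vector $f_T\in\Q\otimes M_\sigma$. Start
with the generator of $\Delta(\lambda)$. At a letter $y$, replace the
current vector $f$ by $f^a$, where $a=a_{T(y)}$. At a block, keep the
vector. Each letter $y$ gives a self-adjoint endomorphism $X_y$ of
$M_\sigma$, and $X_yf_T=\theta_{T(y)}f_T$. The integers $\theta_b$ are
distinct, so the $f_T$ are pairwise orthogonal.

\begin{lem}\label{lem:triangular}
The $f_T$ form a basis of $\Q\otimes M_\sigma$, and are related to an
$\OO$-basis of $M_\sigma$ by a unitriangular matrix.
\end{lem}

\begin{proof}
Let $\kappa$ be a state and let $i\in\{0,1\}$. Apart from the boxes
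added to full blocks, all removable boxes of $\kappa$ have residue
$-1$. So the sections of $E_i\Delta(\kappa)$ are the Weyl modules of
the states obtained by emptying a block of colour $i$. Each is
generated by the image of the corresponding $f^a$.

Every weight of $\Delta(\kappa)$ has last coordinate at least
$\kappa_t$. Thus $R_m\Delta(\kappa)=0$ if $m<\kappa_t$, while
$R_{\kappa_t}\Delta(\kappa)$ is the Weyl module for $\GL_{t-1}$ with
the same generator. So the functors belonging to the last block delete
that block if it is empty, and give zero if it is full.

By induction, each intermediate module has a Weyl filtration indexed
by the partial histories, whose sections are generated by the images
of the corresponding vectors. At the end the sections are copies of
$\OO$, and the lemma follows.
\end{proof}

We now group the factors in Lemma \ref{lem:norm} by blocks. For a
block $b'$ below $b$, put $u=\theta_b-\theta_{b'}$. The step which
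empties $b$ multiplies the norm by
\begin{equation}\label{stepnorm}
2^{-i_b}\prod_{b'}\frac{u}{u+1+i_{b'}}\
\prod_{b'\text{ full}}\Bigl(1-\frac1{u^2}\Bigr),
\end{equation}
where $b'$ runs over the blocks below $b$ in the current state. Indeed,
the first row of $b'$ contributes $u/(u+1)$ if $b'$ is empty and
$(u-1)/u$ if it is full. A second row contributes $(u+1)/(u+2)$, and a
second row of $b$ itself contributes $1/2$. Note that
$u+1+i_{b'}\equiv i_b+1\pmod p$ is a unit of $\OO$.

\begin{lem}\label{lem:start}
The form on $M_{\sigma^0}$ is nondegenerate modulo $p$. If each letter
$y$ of layer $c$ acts as $X_y-i_c$, then $M_{\sigma^0}/pM_{\sigma^0}$
is a free $H$-module of rank one.
\end{lem}

\begin{proof}
By Lemma \ref{lem:triangular}, the Gram determinant is
$\prod_T\langle f_T,f_T\rangle$. For $\sigma^0$, only pairs $b,b'$ in
the same list $B_c$ occur in \eqref{stepnorm}, and then $p$ divides
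$u$. Such a pair contributes a unit times $u$ if $b'$ is emptied
before $b$, and a unit times $u^{-1}$ otherwise. Each case occurs for
half of the histories, so the determinant is a unit.

On $M\otimes V_t^*\otimes V_t^*$, the two operators $X_1,X_2$ and the
flip $s$ of the last two factors satisfy
\begin{equation}\label{hecke}
X_2=sX_1s-s .
\end{equation}
The letters of a layer are consecutive in $\sigma^0$. So the tensor
product of the degenerate affine Hecke algebras of ranks $N_c$ acts on
$M_{\sigma^0}/pM_{\sigma^0}$, and each $X_y-i_c$ acts nilpotently. By
Kato's theorem \cite[\S4.3]{Kl} there is just one simple module with
this property. It has dimension $\prod N_c!$, its polynomial action
factors through $H$, and its socle over $H$ is simple. By Lemma
\ref{lem:histories} our module has the same dimension, so it is this
simple module. Since $H$ is a local self-injective algebra of
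dimension $\prod N_c!$, the module is isomorphic with $H$.
\end{proof}

\begin{lem}\label{lem:exchange}
Let $\sigma,\sigma'$ be consecutive schedules, with vectors
$f_T,f'_T$. There is an isomorphism of $\OO$-modules
$\psi:M_\sigma\to M_{\sigma'}$ with $\psi f_T=\pm f'_T$ for all $T$.
The ratio $\langle f'_T,f'_T\rangle/\langle f_T,f_T\rangle$ is
\begin{align*}
\frac{u}{u+1+i_b},\quad u&=\theta_{T(y)}-\theta_b,
&&\text{if a pair $(y,b)$ is exchanged,}\\
1-u^{-2},\quad u&=\theta_{T(y)}-\theta_{T(x)},
&&\text{if a pair $(y,x)$ is exchanged.}
\end{align*}
\end{lem}

\begin{proof}
The ratios can be read off from \eqref{stepnorm}. By Lemma
\ref{lem:triangular}, any $\OO$-linear map with $\psi f_T=\pm f'_T$
has determinant $\pm1$ in suitable bases. So we need only construct
such a map. Let $M$ be the $\GL_t$-module reached just before the
exchanged pair is applied, and let $f$ be the vector of $T$ at that
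stage, of weight $\kappa$. We define a module homomorphism at this
stage and apply the remaining functors to it.

Suppose the pair is $(y,b)$, with $y$ of colour $i$. Let $R$ be the
functor belonging to $b$, which lowers the rank from $t$ to $t'$. We
map $E_iRM$ to $RE_iM$ by the inclusion
$RM\otimes V_{t'}^*\subseteq R(M\otimes V_t^*)$, followed by
projection to the summand $RE_iM$. Let $g$ and $g'$ be the vectors
$f^a$ formed for $\GL_{t'}$ and for $\GL_t$, where $a=a_{T(y)}$.

Decompose $g$ according to the summands $\Delta(\kappa-\ep_s)$ of
$\Delta(\kappa)\otimes V_t^*$ over $\Q$. The block $b$ is empty. So a
summand with $s>t'$ has residue $-1$, and is removed by the
projection. For $s\le t'$, the $\GL_{t'}$-module
$R\Delta(\kappa-\ep_s)$ is irreducible over $\Q$, and comparison of
highest weights leaves only $s=a$. Thus the image of $g$ is a multiple
of $g'$. The vector $f\otimes x_a-g$ lies in other isotypic components
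for $\GL_{t'}$, so
$$
\langle g,g'\rangle=\langle f\otimes x_a,g'\rangle=\langle g',g'\rangle .
$$
Hence the image of $g$ is $g'$.

Suppose next that the pair is $(y,x)$. We use the flip $s$, followed
by projection to the summand with the two residues interchanged. Let
$g,g'$ be the vectors obtained from $f$ by the two steps, in the old
and the new order. The eigenvalues of $(X_1,X_2)$ on $g$ are
$(\theta_{T(x)},\theta_{T(y)})$. By \eqref{hecke}, the vector
$g''=sg+u^{-1}g$ has these eigenvalues interchanged. It is a highest
weight vector, so it is a multiple of $g'$. As $x$ and $y$ have
different colours, the projection of $sg$ is $g''$. Since $g''$ is
orthogonal to $g$, we have
$$
\langle g'',g''\rangle=(1-u^{-2})\langle g,g\rangle
=\langle g',g'\rangle .
$$
Therefore $g''=\pm g'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:euler}]
We identify $M_{\sigma^1}$ with $M_{\sigma^0}$ by Lemma
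\ref{lem:exchange}. The form on $M_{\sigma^1}$ then becomes
$\langle v,\Theta w\rangle$. Here $\Theta$ is the product, over the
pairs \eqref{inversions}, of the operators
$$
\frac{X_y-\theta_b}{X_y-\theta_b+1+i_b}\qquad\text{and}\qquad
\frac{(X_y-X_x-1)(X_y-X_x+1)}{(X_y-X_x)^2}.
$$
The denominators are invertible over $\OO$. Now reduce modulo $p$. An
operator of the first kind becomes a unit of $H$ if $y$ and $b$ have
different colours, and a unit times $y$ if they have the same colour.
The latter happens just for the pairs $(z_c,b)$ with $b\in D_c$. In an
operator of the second kind, $X_y-X_x$ becomes $\pm1+y-x$. As $p$ is
odd, that operator becomes a unit times $x-y$. So $\Theta$ becomes a
unit times $\eu$, and Lemma \ref{lem:start} completes the proof.
\end{proof}

\section{Transfer operators}\label{sec:transfer}

We use standard Schubert calculus; see \cite{Fu}. If the layer $c$ is
unmarked, let $Y_c$ be the Grassmannian whose tautological subbundle
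and quotient bundle have Chern roots $U_c$ and $Q_c$. If it is marked,
let $Y_c$ be the projective bundle over this Grassmannian which splits
off the root $z_c$. The ring $H_c$ is free over its subring
$H'_c=H^*(Y_c;\F)$. The rank is $k_c!\,q_c!$ in the first case and
$k_c!\,(q_c-1)!$ in the second. Let $C$ be the product of these ranks.
Since $\eu$ lies in $H'=\bigotimes H'_c$, Poincar\'e duality gives
\begin{equation}\label{pairing}
\dim\eu H=C\cdot\rank\Bigl((v,w)\mapsto\int\eu\,vw\Bigr),
\qquad v,w\in H'.
\end{equation}
We give the variables degree $1$.

Let $\Lambda_k$ be the ring of symmetric polynomials over $\F$ in $k$
variables. We write $s_\nu$ for the Schur polynomials and $e_j$ for
the elementary ones. Put $k_{h+1}=0$. For $w\in H'_c$ define
$\tau_c(w):\Lambda_{k_c}\to\Lambda_{k_{c+1}}$ by
$$
\tau_c(w)g=\int_{Y_c}g(U_c)\,w\,\zeta_c
\prod_{y\in Q_c,\ x\in U_{c+1}}(x-y),
$$
where $\zeta_c=z_c^{q_c}$ if the layer is marked and $\zeta_c=1$
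otherwise. Here the $x$ are treated as indeterminates. Then
\begin{equation}\label{composite}
\int\eu\,(w_1\otimes\cdots\otimes w_h)
=\tau_h(w_h)\cdots\tau_1(w_1)\,1 .
\end{equation}
Overall signs do not affect ranks, and we omit them from now on.

\begin{lem}\label{lem:transfer}
Let $(k,q)$ be a layer, and let $k'$ be the value of $k$ in the next
layer.

\par\noindent{\rm(a)} Suppose the layer is unmarked. Then $\tau(1)$
kills $s_\nu$ if $\nu_1>q$. For $\nu_1\le q$ we have
$$
\tau(1)s_\nu=
\begin{cases}
s_\nu&\text{if $k'=k$},\\
s_{(q,\nu)}&\text{if $k'=k+1$},\\
s_\mu&\text{if $k'<k$ and $\nu=(q^{k-k'},\mu)$},\\
0&\text{if $k'<k$ and $\nu$ is not of this form}.
\end{cases}
$$

\par\noindent{\rm(b)} If the layer is marked, then $\tau(z^j)$ is
multiplication by $e_{j+1}$, followed by the operator in {\rm(a)}.
\end{lem}

\begin{proof}
On the Grassmannian we have $s_{\eta'}(-Q)=s_\eta(U)$, where $\eta'$
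is the conjugate partition. So the dual Cauchy identity reads
$$
\prod(x-y)=\sum_{\mu}s_\mu(x)\,s_{\hat\mu}(U),
$$
where $\hat\mu$ is the complement of $\mu$ in the $k'\times q$
rectangle. The integral of $s_\nu(U)s_{\hat\mu}(U)$ is $1$ if $\nu$
and $\hat\mu$ are complementary in the $k\times q$ rectangle, and is
$0$ otherwise. This gives (a). Integration along the projective bundle
sends $z^{q+j}$ to the complete symmetric polynomial of degree $j+1$
in $Q$. Up to sign this is $e_{j+1}(U)$, which gives (b).
\end{proof}

Let $P$ be the vector space over $\F$ with basis
$\chi_0,\chi_1,\dots$, and put $\chi_{-1}=0$. Define operators on $P$
by
$$
A\chi_j=\chi_{j+1}+\chi_{j-1},\qquad
\pi_J\chi_j=\begin{cases}\chi_j&\text{if $j\le J$},\\
0&\text{otherwise}.\end{cases}
$$
We embed the part of $\Lambda_2$ of degree $D$ in $P$ by
$s_\nu\mapsto\chi_{\nu_1-\nu_2}$. Multiplication by $e_1$ then becomes
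$A$, and multiplication by $e_2$ becomes the identity. Suppose the
input has degree $D$ and the next layer has $k=2$. By Lemma
\ref{lem:transfer}, the marked layer $(2,D+1)$ performs $A$, and the
unmarked layer $(2,\lfloor(D+J)/2\rfloor)$ performs $\pi_J$. We call
any product of the operators $A$ and $\pi_J$ a {\em program}.

\begin{lem}\label{lem:program}
Let $P^{\rm ev}$ be the span of the $\chi_j$ with $j$ even. Every
linear map from a finite-dimensional subspace of $P^{\rm ev}$ to
$P^{\rm ev}$ is the restriction of a program.
\end{lem}

\begin{proof}
Fix $n\ge2$. Let $P_0$ have basis $\chi_0,\chi_2,\dots,\chi_{2n-2}$,
and let $P_1$ have basis $\chi_1,\chi_3,\dots,\chi_{2n-1}$. We denote
either basis by $v_1,\dots,v_n$. The invertible maps $P_0\to P_0$
performed by programs form a finite group $\Gamma$. Since $A$ and the
$\pi_J$ are symmetric matrices, $\Gamma$ is closed under
transposition. We claim that it contains $\SL_n(\F)$.

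Identify $\chi_j$ with $(x^{j+1}-x^{-j-1})/(x-x^{-1})$, so that $A$ is
multiplication by $x+x^{-1}$ and $\chi_{-j-2}=-\chi_j$. If $q$ is a
power of $p$, then $A^q\chi_j=\chi_{j+q}+\chi_{j-q}$. Take $q>4n+2$.
For $0\le j,J<2n$ we find
$$
\pi_{2n-1}A^q\pi_{q+J}A^q\chi_j=
\begin{cases}2\chi_j&\text{if $j\le J$},\\
\chi_j&\text{otherwise}.\end{cases}
$$
These maps are invertible, because $p$ is odd. Taking quotients, we
see that the diagonal matrices $g_i=1+v_iv_i^{T}$ are performed by
programs, both on $P_0$ and on $P_1$.

The map $A:P_0\to P_1$ has the upper unitriangular matrix $B$ given by
$Bv_i=v_i+v_{i-1}$, and $\pi_{2n-2}A:P_1\to P_0$ has matrix $B^T$. So
$\Gamma$ contains
$$
(B^TB)^{-1}(B^Tg_nB)\,g_n^{-1}=B^{-1}g_nB\,g_n^{-1}=1+wv_n^T ,
$$
where $w_n=0$ and $w_i=\pm\frac12$ for $i<n$. The commutator of this
matrix with $g_i$ is a nontrivial elementary matrix in position
$(i,n)$. These elementary matrices and their transposes generate
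$\SL_n(\F)$, which proves the claim.

Finally, any square matrix $M$ is the upper left block of the matrix
$\left(\begin{smallmatrix}M&1\\-1&0\end{smallmatrix}\right)$, which
has determinant $1$. We perform this matrix and then apply a suitable
$\pi_J$.
\end{proof}

A {\em gate} of size $q$ is the following sequence of layers:
$$
(2,q),\quad\underbrace{(3,q+1),\dots,(3,q+1)}_{p\text{ marked layers}},
\quad(2,q).
$$
The two outer layers are unmarked, and the next layer is assumed to
have $k=2$. The {\em interior} of the gate consists of its marked
layers. Let $W$ be the part of degree $1$ in the tensor product of the
rings $H'_c$ of the interior.

\begin{lem}\label{lem:gate}
{\rm(a)} If $w_c=1$ throughout the interior, then the composite of the
operators $\tau_c(w_c)$ of the gate is zero on all of $\Lambda_2$,
whatever the classes $w_c$ of the two outer layers.

\par\noindent{\rm(b)} There is a linear surjection
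$\beta:W\to\F e_1^p\oplus\F e_1^{p-2}e_2\subset\Lambda_2$ with the
following property. If we insert $w\in W$ in the interior and $1$ in
the outer layers, then the gate acts on polynomials of degree at most
$q-p$ as multiplication by $\beta(w)$.
\end{lem}

\begin{proof}
Write $[g]$ for the result of discarding from $g\in\Lambda_2$ all
$s_\nu$ with $\nu_1>q$. The discarded Schur polynomials span an ideal,
and the same is true in $\Lambda_3$. So by Lemma \ref{lem:transfer},
if the outer classes are $1$, the gate acts as follows. It sends
$s_\nu$ with $\nu_1\le q$ to $s_{(q,\nu)}$, multiplies by some
$\phi\in\Lambda_3$ determined by the interior, and then extracts the
coefficients of the $s_{(q+1,\mu)}$ with $\mu_1\le q$.

Such a coefficient is the coefficient of
$t^{q+3}x_1^{\mu_1+1}x_2^{\mu_2}$ in the product of $\phi(t,x_1,x_2)$
with the alternant of exponents $(q+2,\nu_1+1,\nu_2)$. The exponents
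of $x_1$ and $x_2$ here are at most $q+1$. So only the terms of the
alternant containing $t^{q+2}$ contribute. Thus the gate is
$g\mapsto[\phi'g]$, where $\phi'\in\Lambda_2$ is the coefficient of
$t$ in $\phi$. Classes in the outer layers merely multiply $\phi'g$ by
further elements of $\Lambda_2$.

With no class in the interior, $\phi=e_1^p$ and $\phi'=0$. This proves
(a). The space $W$ is spanned by the classes $e_1(U_c)$ and $z_c$.
These give $\phi=e_1^{p+1}$ and $\phi=e_1^{p-1}e_2$, so
$\phi'=e_1^p$ and $\phi'=e_1^p-e_1^{p-2}e_2$, respectively. This
proves (b).
\end{proof}

\section{Proof of Theorem \ref{thm:tensor}}\label{sec:pf:tensor}

Identify the standard basis of $\F^d$ with the vectors
$\xi_s=A^{4s}\chi_0$ $(0\le s<d)$. The $2d$ vectors $A^{p+1}\xi_s$ and
$A^{p-1}\xi_s$ lie in $P^{\rm ev}$. They are linearly independent,
since they are obtained from $\chi_0$ by distinct powers of $A$. So by
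Lemma \ref{lem:program}, for each pair $M_0,M_1$ of $d\times d$
matrices there is a program $\Pi(M_0,M_1)$, whose first step is $A$,
such that
\begin{equation}\label{pair}
\Pi(M_0,M_1)\,A^{p}\xi_s=M_0\xi_s,\qquad
\Pi(M_0,M_1)\,A^{p-2}\xi_s=M_1\xi_s .
\end{equation}
There is also a program $\Pi_0$ which fixes $\xi_0=\chi_0$ and kills
the other $\xi_s$. As $p$ and $d$ are fixed, only finitely many
programs are involved, and we choose them once and for all.

Let $f$ be given by the matrices $M_{j,0},M_{j,1}$. We build a chain
from left to right, keeping a counter $D$, which is initially $0$. For
$j=1,\dots,\ell$ we do two things. First we append a gate of size
$D+p$, and increase $D$ by $p$. Then we append the layers performing
$\Pi(M_{j,0},M_{j,1})$ on inputs of degree $D$, increasing $D$ by one
at each factor $A$. At the end we append $\Pi_0$ in the same way. Now
$D$ is even, and we finish with the unmarked layer $(2,D/2)$. By Lemma
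\ref{lem:transfer}, this last layer returns the coefficient of
$\chi_0$. The chain has $O(\ell)$ layers, each with $N_c=O(\ell)$.

Let $W_j$ be the space $W$ of the $j$th gate. Suppose we insert in
\eqref{composite} an element $w_j\in W_j$ for each $j$, and nothing
else. Then the counter records the actual degree at every stage. If
$\beta(w_j)=e_1^p$, put $a_j=0$; if $\beta(w_j)=e_1^{p-2}e_2$, put
$a_j=1$. By Lemma \ref{lem:gate}(b) and \eqref{pair},
\begin{equation}\label{value}
\int\eu\,w_1\cdots w_\ell=\pm f(a_1,\dots,a_\ell),
\end{equation}
with a fixed sign. In general the integral is multilinear in the
$\beta(w_j)$.

Now let $w=\bigotimes w_c\in H'$ be any product of homogeneous
classes. All the operators in \eqref{composite} are homogeneous. So,
by the calculation just made, the integral of $\eu w$ vanishes unless
$w$ has total degree $\ell$. By Lemma \ref{lem:gate}(a), it also
vanishes unless $w$ has positive degree in the interior of each of the
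$\ell$ gates. Therefore $w$ contributes only if it has degree exactly
$1$ in each interior and degree $0$ elsewhere.

It follows that $w\mapsto\int\eu w$ factors through the surjection of
algebras
$$
H'\longrightarrow\bigotimes_{j=1}^{\ell}
\bigl(\F\oplus W_j/\ker\beta\bigr),
$$
in which each plane $W_j/\ker\beta$ has square zero. The target is the
direct sum, over $S\subseteq\{1,\dots,\ell\}$, of the spaces
$\bigotimes_{j\in S}W_j/\ker\beta$. Under the form in \eqref{pairing},
the summand for $S$ pairs only with the summand for its complement. By
\eqref{value}, the matrix of this pairing is $\pm f_S$. So the form
has rank $\rho(f)$. Theorem \ref{thm:tensor} now follows from
\eqref{pairing} and Proposition \ref{prop:euler}. \qed

\section{Proof of Theorems \ref{thm:main} and \ref{thm:word}}
\label{sec:pf:main}

We first pass from $\rho$ to the rank of a single matrix. Let $\Sigma$
be a fixed finite set. We regard a matrix $G(\ba,\bb)$, with
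$\ba,\bb\in\Sigma^\ell$, as a function on $(\Sigma\times\Sigma)^\ell$,
so that it has a width. We call $G$ {\em locally symmetric} if it is
unchanged when $a_j$ and $b_j$ are interchanged, for each $j$
separately. Below, ``bounded'' means bounded independently of the
length and of the interpolation parameters.

\begin{lem}\label{lem:interpolate}
Let $G$ be locally symmetric, of bounded width. In polynomial time one
can compute rational numbers $c_i$, and functions $f_i$ of bounded
width on binary strings, such that $\rank G=\sum_i c_i\,\rho(f_i)$.
\end{lem}

\begin{proof}
Let $g$ be a function on the subsets of a finite ordered set $Z$. We
view it also as a function on $\{0,1\}^Z$. Let $\delta(g)$ be the rank
of the matrix whose $(I,J)$ entry is $g(I\cup J)$ if $I,J$ are
disjoint, and is $0$ otherwise. (This is the dimension of the space of
partial derivatives of the multilinear polynomial with coefficients
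$g$; compare \cite{GKPT}.)

We first express $\delta(g)$ in terms of $\rho$. Replace each element
of $Z$ by a group of $m$ consecutive bits. Define $f_m$ to be $0$ if
some group contains two ones. Otherwise let it be $g(I)$, where $I$ is
the set of groups containing a one. The width of $f_m$ is at most
twice that of $g$.

For a set $S$ of bits, each group lies inside $S$, lies outside $S$,
or is split, and it can be split in $2^m-2$ ways. Delete zero and
repeated rows and columns from $(f_m)_S$. Up to such rows and columns,
what remains is the submatrix of the matrix defining $\delta(g)$ in
which $I$ avoids the outside groups and $J$ avoids the inside groups.
So $\rho(f_m)$ is a polynomial in $2^m-2$ of degree at most $|Z|$,
with coefficients independent of $m$. The coefficient in degree $|Z|$
is $\delta(g)$. We recover it by interpolation from
$m=1,\dots,|Z|+1$.

Next we express $\rank G$ in terms of $\delta$. For $K\ge1$, let $g_K$
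be the coefficient function of the multilinear polynomial
$$
\sum_{\ba,\bb}G(\ba,\bb)\prod_{j=1}^{\ell}
\Bigl(\sum_{k=1}^K\xi_{j,a_j,k}\,\eta_{j,b_j,k}\Bigr).
$$
Order the variables first by $j$ and then by $k$. A finite automaton
can check that, for a given $j$, exactly one $\xi$ and one $\eta$
occur, with the same $k$. It can also remember their labels $a,b$
until the matrix $M_{j,(a,b)}$ of $G$ is applied. So $g_K$ has bounded
width.

The matrix defining $\delta(g_K)$ is a direct sum of blocks. A block
specifies, for each $j$, whether the row index contains a $\xi_j$ and
whether it contains an $\eta_j$. If it contains both or neither, the
index $k$ only produces repeated or zero rows or columns. If it
contains exactly one, the index $k$ produces a tensor factor equal to
the $K\times K$ identity matrix. So $\delta(g_K)$ is a polynomial in
$K$ of degree at most $\ell$. Its coefficient in degree $\ell$ comes
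from $2^\ell$ blocks, each of which is $G$ by local symmetry. This
coefficient is $2^\ell\rank G$, and a second interpolation finishes
the proof.
\end{proof}

The next lemma uses the familiar fact that a deterministic computation
can be detected in the undirected graph of configurations \cite{LP}.

\begin{lem}\label{lem:machine}
There are a $\PSPACE$-complete language and a polynomial-time
algorithm with the following property. Given an input, the algorithm
produces locally symmetric matrices $G,G'$ of bounded width, such that
the input is in the language if and only if $\rank G'-\rank G<2$.
\end{lem}

\begin{proof}
By padding, there is a $\PSPACE$-complete language decided by a
deterministic one-tape machine which always halts and never leaves the
$\ell$ cells of its input. We may assume that for each $\ell$ there is
a single accepting configuration $\bb_0$, and that it differs from the
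initial configuration $\ba_0$.

Write configurations as words in $\Sigma^\ell$, attaching the internal
state to the scanned cell. A move changes two adjacent symbols. After
enlarging $\Sigma$, we perform it in three steps, each of which
changes one symbol: attach the new state, with a mark, to the
neighbouring cell; update the old cell; remove the mark. Write
$\ba\to\bb$ if $\bb$ is obtained from $\ba$ by one step. Halting
configurations and words which are not configurations have no
successor, and every other word has exactly one. The relation is
recognized by a finite automaton reading the pairs $(a_j,b_j)$.

Let $\partial$ be the incidence matrix of this directed graph, and let
$G=\partial\partial^T$ be its Laplacian over $\F$. With brackets
denoting indicator functions,
$$
G(\ba,\bb)=-[\ba\to\bb]-[\bb\to\ba]
+[\ba=\bb]\sum_{\mathbf c}
\bigl([\ba\to\mathbf c]+[\mathbf c\to\ba]\bigr).
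$$
The sum over $\mathbf c$ is carried out by summing the transition
matrices of the automaton at each position. So $G$ has bounded width.
It is symmetric, and vanishes if $\ba,\bb$ differ in two or more
positions, so it is locally symmetric. Let $G'$ be obtained by adding
$1$ to the diagonal entries at $\ba_0$ and $\bb_0$. It has the same
two properties.

A component containing a vertex without successor is a tree, and
contains only one such vertex. So the components of $\ba_0$ and
$\bb_0$ are trees, and they coincide just when the input is accepted.
On a tree $\partial$ is injective, so the kernel of $G$ there consists
of the constant functions. If we add $1$ to one diagonal entry, the
matrix of the tree becomes invertible. Indeed, summing coordinates
shows that a vector in its kernel vanishes at that vertex, and the
vector is then constant. Thus $\rank G'-\rank G$ is $2$ if the two
components differ, and is at most $1$ if they coincide.
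\end{proof}

Combining the two lemmas with Theorem \ref{thm:tensor}, and clearing
denominators, we obtain the following. For every language in $\PSPACE$
one can compute from an input, in polynomial time, integers $c_i$,
words $\FF_i$ and partitions $\lambda^i$ such that the input lies in
the language if and only if
\begin{equation}\label{test}
c_0+\sum_{i\ge1} c_i\dim\FF_iL(\lambda^i)>0 .
\end{equation}
This proves the hardness assertion in Theorem \ref{thm:word}.

Now we compare the various functions. Let $\mathsf D$, $\mathsf W$,
$\mathsf K$ be the matrices of decomposition numbers (a), weight
multiplicities (b), and Kostka numbers, indexed by the partitions of
$r$ with at most $n$ parts. They are unitriangular for the dominance
order, and $\mathsf K=\mathsf D\mathsf W$. Chains in that order have
length at most $r^2$. So each entry of the inverse of one of these
matrices is a signed sum, over chains of polynomial length, of
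products of entries of the matrix. We have
\begin{equation}\label{expand}
\dim\FF L(\lambda)=\sum_\mu(\mathsf D^{-1})_{\lambda\mu}
\dim\FF\Delta(\mu),\qquad
\mathsf D^{-1}=\mathsf W\mathsf K^{-1}.
\end{equation}
The number $\dim\FF\Delta(\mu)$ counts sequences of dominant weights:
$E_i$ lowers a coordinate by removing a box of residue $i$, and $R_m$
passes to an interlacing weight whose sum is smaller by $m$. So this
number lies in $\#\mathrm P$, as do the entries of $\mathsf K$.

For partitions of $r$, put
$\tilde\kappa=p\kappa'+(p-1)(r-1,\dots,1,0)$. By Donkin \cite{Do} and
Erdmann \cite{Er},
\begin{equation}\label{same}
[\Delta(\lambda):L(\mu)]=(T(\mu'):\Delta(\lambda'))
=[S^{\tilde\lambda}:D^{\tilde\mu}].
\end{equation}
Conversely, $[S^\lambda:D^\mu]=[\Delta(\lambda'):L(\mu')]$ for
$p$-regular $\mu$, by James's theorem (see \cite[Ch.~6]{Gr}). Thus
(a), (c) and (d) are obtained from one another by substitutions
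computable in polynomial time.

Let $\phi$ be any of (a)--(d). By \eqref{expand} and \eqref{same}, the
left side of \eqref{test} is a sum, over objects of polynomial size,
of products of polynomially many factors. Each factor is either a
value of $\phi$ or a value of a $\GapP$ function. Hence the left side
lies in $\GapP^\phi$, and $\PSPACE\subseteq\PP^\phi$.

It remains to prove the upper bounds. The Weyl module is a submodule
of $\bigotimes_j\bigwedge^{\lambda'_j}V$, and its contravariant form
is induced by the standard orthonormal basis of that module. Its
$\mu$-weight space has a basis indexed by semistandard tableaux, each
basis vector being the sum over the distinct rearrangements of the
rows of its tableau \cite[Ch.~5]{Gr}. So $\dim1_\mu L(\lambda)$ is the
rank of a matrix of exponential size whose entries are computable in
polynomial space. The rank of an $N\times N$ matrix over $\F$ can be
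found in space polynomial in $\log N$ \cite{Mu,Bo}. Therefore (b) is
computable in polynomial space. By $\mathsf D=\mathsf K\mathsf W^{-1}$
and \eqref{expand}, so are the other three functions and
$\dim\FF L(\lambda)$. In particular $\PP^\phi\subseteq\PSPACE$.
Theorems \ref{thm:main} and \ref{thm:word} are proved. \qed

\section{Applications}\label{sec:apps}

\begin{proof}[Proof of Corollary \ref{cor:noformula}]
If $\phi\in\GapP$, the closure properties of $\GapP$ show that the
left side of \eqref{test} lies in $\GapP$. Hence
$\PSPACE\subseteq\PP$. If $\phi$ is computable in polynomial time with
an oracle from some level of the counting hierarchy, then
$\PSPACE=\PP^\phi$ lies in the next level.
\end{proof}

In particular, unless $\PP=\PSPACE$, there is no rule of
Littlewood--Richardson type for the decomposition numbers of symmetric
groups in any odd characteristic. Nor can they be assembled from
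functions in $\GapP$ by summing over combinatorial objects, taking
products, and inverting matrices which are unitriangular for the
dominance order. Since the functions are computable in polynomial
space, some hypothesis from complexity theory is to be expected here:
an unconditional statement would separate $\GapP$ from polynomial
space.

\begin{example}
Let $p=3$, and take the chain consisting of one marked layer $(1,1)$.
There are three blocks, of lengths $6,4,2$, so
$$
\lambda=(7,5,2),\qquad\FF=R_6R_4E_0R_2E_0 .
$$
By \eqref{stepnorm}, the two histories have norms $4/7$ and $9/16$.
Here $H=\F[z]/(z^2)$ and $\eu=z$. Thus $\dim\FF\Delta(\lambda)=2$ and
$\dim\FF L(\lambda)=1$.

For a family in which the prime matters, take $2j$ marked layers, each
equal to $(2,j)$. By Lemma \ref{lem:transfer}, $\eu$ has top degree in
$H'$, and its integral is the coefficient of $s_{(j,j)}$ in
$e_1^{2j}$. So $\FF L(\lambda)=0$ if and only if $p$ divides the $j$th
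Catalan number.
\end{example}

\begin{remark}\label{rem:scope}
Two questions remain open. Our construction needs a third residue for
the corners of the blocks, and uses that $2$ is invertible, so it says
nothing about $p=2$. Also, for the functions (a)--(d) we have proved
hardness only under counting reductions, because \eqref{expand} is a
sum with exponentially many terms. We expect that they are
$\PSPACE$-hard under polynomial-time reductions, as the function of
Theorem \ref{thm:word} is.
\end{remark}

\begin{thebibliography}{GKPT}\frenchspacing\raggedright
\small

\bibitem[\sf Bo]{Bo} A. Borodin, On relating time and space to size
and depth, {\em SIAM J. Comput.} {\bf6} (1977), 733--744.

\bibitem[\sf Br]{Br} F. Brenti, Lattice paths and Kazhdan--Lusztig
polynomials, {\em J. Amer. Math. Soc.} {\bf11} (1998), 229--259.

\bibitem[\sf BK]{BK} J. Brundan and A. Kleshchev, On translation
functors for general linear and symmetric groups, {\em Proc. London
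Math. Soc.} {\bf80} (2000), 75--106.

\bibitem[\sf CR]{CR} J. Chuang and R. Rouquier, Derived equivalences
for symmetric groups and $\mathfrak{sl}_2$-categorification, {\em Ann.
of Math.} {\bf167} (2008), 245--298.

\bibitem[\sf Do]{Do} S. Donkin, On tilting modules for algebraic
groups, {\em Math. Z.} {\bf212} (1993), 39--60.

\bibitem[\sf DG]{DG} S. Doty and A. Giaquinto, Presenting Schur
algebras, {\em Int. Math. Res. Not.} (2002), no. 36, 1907--1944.

\bibitem[\sf Er]{Er} K. Erdmann, Decomposition numbers for symmetric
groups and composition factors of Weyl modules, {\em J. Algebra}
{\bf180} (1996), 316--320.

\bibitem[\sf FFK]{FFK} S. Fenner, L. Fortnow, and S. Kurtz,
Gap-definable counting classes, {\em J. Comput. System Sci.} {\bf48}
(1994), 116--148.

\bibitem[\sf Fu]{Fu} W. Fulton, {\em Young Tableaux}, Cambridge
University Press 1997.

\bibitem[\sf GKPT]{GKPT} I. Garc\'ia-Marco, P. Koiran, T. Pecatte, and
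S. Thomass\'e, On the complexity of partial derivatives, {\em Proc.
STACS 2017}.

\bibitem[\sf Gr]{Gr} J.A. Green, {\em Polynomial Representations of
$\GL_n$}, Lecture Notes in Math. {\bf830}, Springer-Verlag 1980.

\bibitem[\sf IPP]{IPP} C. Ikenmeyer, I. Pak, and G. Panova, Positivity
of the symmetric group characters is as hard as the polynomial time
hierarchy, {\em Int. Math. Res. Not.} (2024), no. 10, 8442--8458.

\bibitem[\sf Ja]{Ja} J.C. Jantzen, {\em Representations of Algebraic
Groups}, 2nd ed., Amer. Math. Soc. 2003.

\bibitem[\sf JMW]{JMW} D. Juteau, C. Mautner, and G. Williamson,
Parity sheaves, {\em J. Amer. Math. Soc.} {\bf27} (2014), 1169--1212.

\bibitem[\sf Kl]{Kl} A. Kleshchev, {\em Linear and Projective
Representations of Symmetric Groups}, Cambridge University Press 2005.

\bibitem[\sf LP]{LP} H.R. Lewis and C.H. Papadimitriou, Symmetric
space-bounded computation, {\em Theoret. Comput. Sci.} {\bf19} (1982),
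161--187.

\bibitem[\sf Mu]{Mu} K. Mulmuley, A fast parallel algorithm to compute
the rank of a matrix over an arbitrary field, {\em Combinatorica}
{\bf7} (1987), 101--104.

\bibitem[\sf Pa]{Pa} I. Pak, What is a combinatorial interpretation?,
in: {\em Open Problems in Algebraic Combinatorics}, Proc. Sympos. Pure
Math. {\bf110}, Amer. Math. Soc. 2024.

\bibitem[\sf RW]{RW} S. Riche and G. Williamson, Smith--Treumann
theory and the linkage principle, {\em Publ. Math. IH\'ES} {\bf136}
(2022), 225--292.

\bibitem[\sf VV]{VV} M. Varagnolo and E. Vasserot, On the
decomposition matrices of the quantized Schur algebra, {\em Duke Math.
J.} {\bf100} (1999), 267--297.

\bibitem[\sf We]{We} B. Webster, Knot invariants and higher
representation theory, {\em Mem. Amer. Math. Soc.} {\bf250} (2017),
no. 1191.

\bibitem[\sf Wi]{Wi} G. Williamson, Schubert calculus and torsion
explosion, {\em J. Amer. Math. Soc.} {\bf30} (2017), 1023--1046.

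\end{thebibliography}

\end{document}
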